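\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\calclayout

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ot}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
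\newcommand{\Mbar}{\overline{M}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sV}{\mathsf{V}}

\begin{document}

\title{Quot Schemes and the Holomorphic Ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a complete intersection $X$ in a product of projective spaces we attach virtual classes on Quot schemes of the universal stable curve. We prove a wall-crossing formula which writes them as sums over stable graphs of quasimap classes. When $X$ is Calabi-Yau, we show that their generating series is a rational function in every genus. For threefolds, the wall-crossing formula is a BCOV Feynman rule and the rational function is its holomorphic ambiguity. This answers a question of Ciocan-Fontanine and Kim.
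\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a Calabi-Yau threefold which is a complete intersection in a product of projective spaces. Let $Q^{0+}_{g,n}(X,d)$ be the moduli stack of $(0+)$-stable quasimaps to $X$, see \cite{MOP,CKM}, and for $g\geq 2$ put
\[ F_g(q):=\sum_d q^d\deg\,[Q^{0+}_{g,0}(X,d)]^{\vir}. \]
By the wall-crossing theorem of Ciocan-Fontanine and Kim \cite{CK}, extended to general GIT quotients by Zhou \cite{Zh}, the series $I_0^{2g-2}F_g$ is the Gromov-Witten potential of $X$, written in the coordinates $q$ of the mirror family. Here $I_0$ is the holomorphic period.

Bershadsky, Cecotti, Ooguri, and Vafa \cite{BCOV} predicted that $F_g$ has two parts. The first is a sum of Feynman diagrams, built from lower genus data and from transcendental series called propagators. The second is a rational function of $q$, the \emph{holomorphic ambiguity}. For the quintic this was proved by Chang, Guo, and Li \cite{CGL1,CGL2}; see \cite{GJR} for another approach and \cite{CGYZ} for the conifold gap. In these works the ambiguity is defined as what remains once the diagrams have been subtracted. Ciocan-Fontanine and Kim asked in \cite[\S1.5]{CK} whether it has a meaning of its own in quasimap theory.

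We show that it does. The stability condition $0+$ eliminates rational tails, but it still keeps base-points away from the nodes, at the cost of chains of rational bridges of arbitrary degree. If this last restriction is dropped, one arrives at Grothendieck's Quot scheme of the universal stable curve. We prove that the passage from quasimaps to the Quot scheme is one further wall-crossing, whose correction terms are the Feynman diagrams, and that the series on the far side is rational. Thus \emph{the holomorphic ambiguity is the virtual count of points of the Quot scheme}.

\subsection{Geometric wall-crossing}
Let $\PP=\prod_{i=1}^k\PP^{N_i-1}$, with hyperplane classes $H=(H_1,\dots,H_k)$. Let $X\subset\PP$ be cut out by general multihomogeneous polynomials $W_1,\dots,W_r$ of nonzero degrees $l_j=(l_{1j},\dots,l_{kj})$. For now the dimension and first Chern class of $X$ are arbitrary.

\begin{Def}\label{def:quot}
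Let $C$ be a nodal curve and $d=(d_1,\dots,d_k)$. A point of $\Quot_d(C,X)$ consists of a map $\rho:C'\ra C$ which replaces some nodes by chains of rational curves, line bundles $L_i$ of degree $d_i$ on $C'$, and sections $s_i\in H^0(C',L_i)^{\oplus N_i}$ with $W_j(s)=0$ for all $j$. We require that no $s_i$ vanish identically on a component not contracted by $\rho$, and that every chain satisfy
\begin{enumerate}
\item[$(\flat)$] each $L_i$ has nonnegative degree on the components of the chain and total degree at most one, and on each component some $L_i$ has degree one.
\end{enumerate}
\end{Def}

The sections may vanish at nodes and along chains. The chains only serve to record the torsion-free sheaves $\rho_*L_i$. For $k=1$, the space $\Quot_d(C,X)$ is a closed subscheme of the Quot scheme of rank one subsheaves of $\cO_C^{\oplus N_1}$.

Letting $(C,p_1,\dots,p_n)$ vary in $\Mbar_{g,n}$ gives a proper Deligne-Mumford stack $\Quot_{g,n}(X,d)$ with a virtual class. For $h_1,\dots,h_n\in\QQ[H]$ and $\gamma_1,\dots,\gamma_n\in H^*(X)$, set
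\begin{align*}
\Omega^\flat_{g,n}(h_1,\dots,h_n)&:=\sum_dq^d\,\pr_*\Big(\prod_a h_a(c_1(L|_{p_a}))\cap[\Quot_{g,n}(X,d)]^{\vir}\Big),\\
\Omega^{0+}_{g,n}(\gamma_1,\dots,\gamma_n)&:=\sum_dq^d\,\pr_*\Big(\prod_a ev_a^*\gamma_a\cap[Q^{0+}_{g,n}(X,d)]^{\vir}\Big),
\end{align*}
where $\pr$ is the map to $\Mbar_{g,n}$. Both series lie in $H^*(\Mbar_{g,n})[[q]]$. We allow insertions which are polynomials in a variable $z$, standing for the $\psi$-class of $\Mbar_{g,n}$ at that marking.

Given such a collection $\Omega$ and a symmetric two-tensor $V(z,w)$ of insertions, write
\[ (e^V\Omega)_{g,n}:=\sum_\Gamma\frac{1}{|\Aut\,\Gamma|}\,\xi_{\Gamma*}\Big(\bigotimes_v\Omega_{g(v),n(v)}\Big). \]
The sum is over stable graphs, $\xi_\Gamma$ is the gluing map, and $V$ is inserted at the two halves of every edge. Expanding edge by edge gives $e^Ve^{V'}=e^{V+V'}$.

The wall-crossing involves two equivariant genus zero series, defined in \S\ref{genus zero}:
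\[ S(z):\QQ[H]\ra H^*(X)[z][[q]],\qquad K(z,w)\in H^*(X\times X)[z,w][[q]]. \]
The first counts quasimaps from a parametrized line, and is determined by the $I$-function. The second counts quasimaps from a parametrized nodal conic, with the condition $(\flat)$ at its node. Let $\Delta_X$ be the class of the diagonal.

\begin{Thm}\label{Main1}
The coefficients of $V:=(\Delta_X-K(z,w))/(z+w)$ are polynomials in $z,w$. For $2g-2+n>0$ there is an equality
\[ \Omega^\flat_{g,n}(h_1,\dots,h_n)=(e^V\Omega^{0+})_{g,n}\big(S(z)h_1,\dots,S(z)h_n\big) \]
in $H^*(\Mbar_{g,n})[[q]]$.
\end{Thm}

\subsection{Calabi-Yau complete intersections}
Assume from now on in the Introduction that $\sum_jl_{ij}=N_i$ for all $i$. Let $\fd(q)$ be the resultant of the $k$ homogeneous forms
\begin{equation}\label{forms}
H_i^{N_i}-q_i\prod_j(l_j\cdot H)^{l_{ij}},\qquad i=1,\dots,k.
\end{equation}
It satisfies $\fd(0)=1$, and for the quintic it is the conifold discriminant $1-5^5q$.

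\begin{Thm}\label{Main2}
For a Calabi-Yau complete intersection of any dimension and $2g-2+n>0$,
\[ \Omega^\flat_{g,n}(h_1,\dots,h_n)\in H^*(\Mbar_{g,n})\ot\QQ[q,\fd(q)^{-1}]. \]
\end{Thm}

When $X$ is a threefold and $g\geq2$, the virtual dimension of $\Quot_{g,0}(X,d)$ is zero. Hence
\[ f_g(q):=\sum_dq^d\deg\,[\Quot_{g,0}(X,d)]^{\vir} \]
is a rational function. In the case of the quintic this takes a simple form.

\begin{Cor}\label{cor:poly}
For the quintic and $g\geq 2$, the number $5^{-5d}\deg\,[\Quot_{g,0}(X,d)]^{\vir}$ is a polynomial in $d$ for $d>5g-5$.
\end{Cor}
\begin{proof}
The only finite pole of $f_g$ is at $5^{-5}$, and $f_g=O(q^{5g-5})$ at infinity by Remark \ref{growth}.
\end{proof}

\subsection{Relation with Mirror Symmetry}\label{mirror}
In this subsection $X$ is a connected threefold with $H^1(X)=0$ and with $H^2(X)$ spanned by the $H_i$. Choose monomials in $H$ which form a basis of $H^{ev}(X)$. In this basis $S(z)$ is an invertible matrix, and
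\[ U(z):=S(z)^{-1}S(0) \]
is unipotent. Its entries are expressions in the periods of the mirror family and their derivatives. For the quintic they amount to the generators of Yamaguchi and Yau \cite{YY}, see \S\ref{S and I}.

\subsubsection{The Feynman rule}
Put $P:=-(S(z)^{-1}\ot S(w)^{-1})V$.

\begin{Thm}\label{BCOV}
For $g\geq 2$,
\[ F_g=\int_{\Mbar_g}(e^P\Omega^\flat)_{g,0}=f_g+(\text{graphs with at least one edge}), \]
and all vertex contributions are rational functions of $q$. The propagator satisfies
\begin{equation}\label{propagator}
(z+w)P(z,w)=K^{\rat}(z,w)-U(z)\,G_0^{-1}\,U(w)^T,
\end{equation}
where $K^{\rat}$ has entries in $\QQ(q)[z,w]$ and $G_0$ has entries in $\QQ(q)$.
\end{Thm}

Write $P=\sum P^{ab}e_a\ot e_b$, where the $e_a$ are basis monomials times powers of $z$, and put $F_g(e_a,\dots):=\int (e^P\Omega^\flat)(e_a,\dots)$. Differentiating the graph sum cuts an edge, so
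\[ \frac{\partial F_g}{\partial P^{ab}}=\frac12F_{g-1}(e_a,e_b)+\frac12\sum_{g_1=1}^{g-1}F_{g_1}(e_a)F_{g-g_1}(e_b). \]
These are the holomorphic anomaly equations in propagator form, compare \cite{AL}. The Quot series $f_g$ is their constant of integration.

\subsubsection{Subdivided curves}
Propagators are defined only up to rational terms, called the gauge, and the ambiguity changes with the gauge. In Theorem \ref{BCOV} the gauge is $K^{\rat}$. The gauges of \cite{BCOV,CGL2} have an additional property, which $K^{\rat}$ need not have: the graph sum is an $R$-matrix action in the sense of Givental \cite{Gi2}. Quot schemes also provide a canonical gauge of this kind.

Extract an $m$-th root of the smoothing parameter of each node and resolve the resulting singularities $xy=t^m$ of the universal curve. This replaces each node by a chain of $m-1$ rational curves, and does not change the rational cohomology of the base. Let $f_g^{(m)}$ be the Quot series of the new family of curves, so that $f_g^{(1)}=f_g$.

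\begin{Thm}\label{limit}
For $g\geq2$, the coefficientwise limit $f_g^{\infty}:=\lim_{m\ra\infty}f_g^{(m)}$ exists and is a rational function. There is a unipotent matrix $U_0(z)$ over $\QQ(q)[z]$, independent of $g$, such that $R(z):=S(z)U_0(z)S(0)^{-1}$ is symplectic and
\[ f_g^\infty=\int_{\Mbar_g}(e^{V_\infty}\Omega^{0+})_{g,0},\qquad V_\infty=\frac{\Delta_X-(R(z)\ot R(w))\Delta_X}{z+w}. \]
Here $R$ acts as the identity on $H^3(X)$.
\end{Thm}

For the quintic, this graph sum has the form of the $A$-model Feynman rule in \cite[Theorem 2]{CGL2}. That rule is identified with the original rule of \cite{BCOV} in \cite[Theorem 3]{CGL2}.

\subsubsection{Genus one}\label{genus one}
For the quintic, a direct calculation on the Quot scheme (\S\ref{elliptic}) gives
\begin{equation}\label{f1}
\int_{\Mbar_{1,1}}\Omega^\flat_{1,1}(H)=-\frac{25}{12}-\frac{7}{60}\cdot\frac{5^5q}{1-5^5q}.
\end{equation}
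Here $V=O(q^2)$, $I_0=1+120q+\cdots$, the mirror map is $\log q+770q+\cdots$, and $\chi_{\mathrm{top}}(X)=-200$. Combined with \cite{CK}, the coefficient of $q$ in Theorem \ref{Main1} reads
\[ -\frac{7}{60}\cdot5^5=-\frac{25}{12}\cdot770+N_{1,1}+120\cdot\frac{200}{24}, \]
where $N_{1,1}$ is the Gromov-Witten invariant of genus one and degree one. This gives $N_{1,1}=2875/12$, in agreement with the number of lines.

\subsection{Final remarks}
Our results identify the ambiguity, but do not evaluate it for $g\geq 2$. Nor do they recover the sharper degree bounds known for the quintic \cite{CGL2,GJR}.

Several ideas below come from elsewhere. Rationality for a fixed $\PP^1$ goes back to Morrison and Plesser \cite{MP}. Gieseker's bundles were used for gauge theory over $\Mbar_{g,n}$ by Frenkel, Teleman, and Tolland \cite{FTT}. Recovering a class from its restrictions to strata is the method of Atiyah and Bott \cite{AB}, applied to field theories by Teleman \cite{Te}. The cone over $X$ serves as a master space in Mixed Spin $P$-field theory \cite{CGL1,CGYZ}; here we twist it by an ample line bundle, which makes the Landau-Ginzburg sector unnecessary. Lemma \ref{shift} is a family version of Givental's derivation of the Picard-Fuchs equation \cite{Gi1}.

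\section{Virtual classes for Quot schemes and quasimaps}

\subsection{Overview}
To compare the two theories we place them in one family, in which each node is free to follow either rule. In this section we construct that family and its virtual class.

\subsection{Set-up and conventions}
Cohomology has rational coefficients and degrees are complex degrees. We use the virtual classes of \cite{BF}. For their extension to Artin stacks, and for proper push-forward and Gysin sequences in that setting, see \cite{Kh}. Generality of the equations means that every subset of them defines a smooth complete intersection in $\PP$. We write $L^{l_j}:=\bigotimes_iL_i^{l_{ij}}$ and denote all universal curves by $\pi$.

Let $\fM$ be the stack of prestable curves, not necessarily connected, whose markings are divided into \emph{light} and \emph{heavy} ones. A \emph{coloring} of a family of curves is a locally constant function from its locus of nodes to $\{+,\flat\}$. The locus of nodes is finite over the base, so colorings form a constructible \'etale sheaf. Hence the stack $\fM^c$ of colored curves is \'etale over $\fM$, and so is smooth. The map to $\fM$ is not separated. Each of the two constant colorings defines an open copy of $\fM$ in $\fM^c$.

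\begin{Def}
The stack $Q_d\ra\fM^c$ parametrizes data $(\rho:C'\ra C,L,s)$ as in Definition \ref{def:quot}, with two changes. First, a chain may also lie over a heavy marking, which then moves to the far end of the chain. Second, $(\flat)$ is imposed only over $\flat$-nodes. Over $+$-nodes and heavy markings we impose
\begin{enumerate}
\item[$(+)$] no $s_i$ vanishes at a node or marking in the fiber of $\rho$, and $L_1\ot\dots\ot L_k$ has positive degree on each curve in that fiber.
\end{enumerate}
There is no condition at light markings.
\end{Def}

Over $\Mbar_{g,n}$ with $\flat$-nodes and light markings, $Q_d$ is $\Quot_{g,n}(X,d)$. Over $\Mbar_{g,n}$ with $+$-nodes and heavy markings, it is $Q^{0+}_{g,n}(X,d)$, and $\rho$ is the stabilization map.

\subsection{Properness}

\begin{Lemma}\label{proper}
The morphism $Q_d\ra\fM^c$ is proper and of Deligne-Mumford type.
\end{Lemma}
\begin{proof}
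Each $L_i$ has nonnegative degree on every component, and there are at most $|d|:=\sum d_i$ contracted components. So the morphism is of finite type. The remaining assertions are local on the base.

\emph{Step 1: Only $\flat$-nodes and light markings.}
By \cite[Theorem 3.1]{EP}, $\cF_i:=\rho_*L_i$ is a flat family of torsion-free rank one sheaves, its formation commutes with base change, and $\rho^*\cF_i\ra L_i$ is surjective. Conversely, by \cite[\S5]{EP}, any such family $\cF$ is the push-forward of $\cO(1)$ from $\PP(\cF)$, a family of curves with one line over each node where $\cF$ is not locally free. For $k=1$ these constructions are mutually inverse.

On Gorenstein curves, duality of torsion-free sheaves is an involution which commutes with base change. Dualizing $s_i$ therefore identifies the pairs $(\cF_i,s_i)$ with the subsheaves $\cF_i^\vee\subset\cO_C^{\oplus N_i}$ which have flat quotient and rank one on every component. These form a proper Quot scheme. The equations $W_j(s)=0$ are closed conditions, so the case $k=1$ follows.

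For general $k$, the pairs $(C',L)$ inducing given $\cF_i$ are the stable maps
\[ C'\ra\PP(\cF_1)\times_C\dots\times_C\PP(\cF_k) \]
whose projection to each factor is a contraction of chains. They have no automorphisms. It remains to see that this condition passes to stable limits. After adding sections, the separatedness of $\Mbar_{g,n}$ shows that a limit $C'\ra C$ contracts only rational trees. The limit covers each exceptional line of each $\PP(\cF_i)$ exactly once, and the component covering it must lie on the chain joining the two branches of the node. Any component of a tree off this chain is then contracted in every factor, and stability rules it out.

\emph{Step 2: Only $+$-nodes.}
Over a discrete valuation ring, add heavy markings at general points so that $C$ becomes stable. Existence and uniqueness of the limit then follow from the properness of $Q^{0+}_{g,n}(X,d)$, proved in \cite{CKM}, where finiteness of automorphisms is also shown.

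\emph{Step 3: The general case.}
Let $C$ be a colored curve over a discrete valuation ring, with an object given on the generic fiber. Away from the nodes and heavy markings, any extension is the flat limit of the subsheaves $L_i^{-1}\subset\cO^{\oplus N_i}$. So extensions can be glued from pieces near these points.

Normalize the $+$-nodes of the generic fiber, discard the chains over them and over the heavy markings, and apply Step 1. This gives an extension near the $\flat$-nodes. It is unique there, because another one would glue to a second solution of the problem in Step 1. Normalizing the $\flat$-nodes instead and applying Step 2 treats the $+$-nodes and heavy markings in the same way.
\end{proof}

\subsection{Perfect obstruction theory}
Let $\fA$ be the stack of contractions $\rho:C'\ra C$ of chains as above, with $C$ colored. A contraction extends uniquely to deformations of $C'$, so $\fA$ is smooth. The map $\fA\ra\fM^c$ pulls the smoothing parameter of a node back to the product of the smoothing parameters of the nodes above it. Let $\fP\ra\fA$ be the smooth stack of $k$-tuples of line bundles on $C'$. As in \cite{CKM}, the dual of
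\begin{equation}\label{POT}
R\pi_*\Big[\bigoplus_iL_i^{\oplus N_i}\xrightarrow{\ dW(s)\ }\bigoplus_jL^{l_j}\Big]
\end{equation}
is an obstruction theory for $Q_d$ over $\fP$.

\begin{Lemma}\label{perfect}
The complex \eqref{POT} has amplitude $[0,1]$.
\end{Lemma}
\begin{proof}
By Serre duality, its $H^2$ at a point is dual to the space of tuples
\[ \beta_j\in H^0(C',\omega_{C'}\ot L^{-l_j})\quad\text{with}\quad\sum_j\beta_j\,dW_j(s)=0. \]
At the generic point of a noncontracted component the $dW_j(s)$ are independent, so all $\beta_j$ vanish on that component. On each component of a chain, $\omega_{C'}\ot L^{-l_j}$ has nonpositive degree. Since $\beta_j$ vanishes where the chain is attached, it vanishes on the whole chain.
\end{proof}

For insertions $h=(h_a)$ at the light markings and a class $\gamma$ on the product of the targets of the heavy markings, define
\[ \Omega(h;\gamma):=\sum_dq^d\,\pr_*\Big(\prod_ah_a(c_1(L|_{p_a}))\,ev^*\gamma\cap[Q_d]^{\vir}\Big)\in H^*(\fM^c)[[q]]. \]
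It may be pulled back to the base of any family of colored curves. In particular it restricts to both $\Omega^\flat$ and $\Omega^{0+}$, and it defines the series $f_g^{(m)}$.

\begin{Lemma}\label{splitting}
The class $\Omega$ is multiplicative in disjoint unions. Under the map which glues two heavy markings into a $+$-node, $\Omega(h;\gamma)$ pulls back to $\Omega(h;\gamma\ot\Delta_X)$.
\end{Lemma}
\begin{proof}
The first claim is clear. For the second we follow \cite{Be}. Let $\fA'$ and $Q'_d$ be the stacks for the unglued curves. The base change of $\fA$ along the gluing map is locally the reduced divisor $t_0\cdots t_a=0$, where the $t$'s smooth the nodes above the new node. Its normalization parametrizes a choice of one of these nodes. Cutting $C'$ there identifies the normalization with $\fA'$. So the Gysin pull-back of $[Q_d]^{\vir}$ is the push-forward of the virtual class of $Q_d\times_{\fA}\fA'$.

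By $(+)$ the chosen node maps to $X$, hence $Q_d\times_{\fA}\fA'=Q_d'\times_{X\times X}X$. The normalization sequence at the node shows that the obstruction theories are compatible over the diagonal of $X$. The claim follows from \cite[Proposition 5.10]{BF}.
\end{proof}

\section{Proof of Theorem \ref{Main1}}

\subsection{Overview}
A class on $\Mbar_{g,n}$ is not determined by its restrictions to the boundary strata. We show that a class on $\fM^c$ \emph{is} determined by its restrictions to the loci with a fixed number of $\flat$-nodes. We then compare the two sides of the formula on these loci.

\subsection{Inserting a parametrized component}\label{bubble}
Let $C\ra Y$ be a family of curves and $p$ a marking with cotangent class $\psi$. Blow up $p\times\{0\}$ in $C\times\AAA^1$, take the proper transform of the marking, and choose a color for the new node. The result is a family over $Y\times[\AAA^1/\CC^*]$, and the cohomology of this stack is $H^*(Y)[u]$, with $u$ the class of the origin.

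The cotangent class at the marking is now $\psi+u$. Over the origin the curve is $C\cup\PP^1$, and restriction to the origin is an isomorphism on cohomology. Over the open point we recover $C$, and restriction sets $u=0$. Therefore \emph{the value of $\Omega$ on $C$ is its value on $C\cup\PP^1$ at $u=0$}. The construction also applies to a branch of a node: normalize, insert the component, and glue again.

\subsection{The genus zero classes}\label{genus zero}
Let $\PP^1_z$ be the line over $B\CC^*$ whose cotangent class at $0$ is $z$. Let $C_{z,w}$ be the conic obtained by gluing $\PP^1_z$ and $\PP^1_w$ at their points $0$, with a $\flat$-node. We regard $\Omega$ as a class on a power of $X$, with one factor for each heavy marking, and define:
\begin{itemize}
\item $S(z)h$ as its value on $\PP^1_z$, with $h$ at a light marking $0$ and a heavy marking $\infty$;
\item $K(z,w)$ as its value on $C_{z,w}$, with heavy markings at the two points $\infty$;
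\item $G(z,w)(h,h')$ as its value on $C_{z,w}$, with $h,h'$ at light markings at these points.
\end{itemize}
The class $K$ is symmetric. Modulo $q$ we have $K=\Delta_X$ and $S(z)h=h|_X$.

\begin{Lemma}\label{tube}
The following hold.
\begin{enumerate}
\item The value of $\Omega$ on $\PP^1_z$ with two heavy markings is $\Delta_X$.
\item $K(z,-z)=\Delta_X$.
\item A light marking with insertion $h$ may be replaced by a heavy marking with insertion $S(\psi)h$.
\end{enumerate}
\end{Lemma}
\begin{proof}
View the class in (1) as an operator $T(z)$ on $H^*(X)[z][[q]]$. Inserting a component at $0$ with a $+$-node and using Lemma \ref{splitting} gives $T(z)=T(z)^2$. Since $T\equiv1$ modulo $q$, we get $T=1$. If the new node is colored $\flat$ instead, the curve over the origin is $C_{z,-z-u}$, and (2) follows. For (3), insert a component at the light marking with a $+$-node and split that node.
\end{proof}

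Part (2) is the first assertion of Theorem \ref{Main1}. If $k=1$, the conditions $(+)$ and $(\flat)$ on a conic agree in degrees at most one, so $V=O(q^2)$.

\subsection{Boundary strata}
We now take $\fM^c$ to consist of connected curves of genus $g$ with $n$ light markings. Let $\fS_a$ be the locus with exactly $a$ nodes of color $\flat$ and any number of $+$-nodes. It is smooth of codimension $a$. Ordering the $\flat$-nodes and their branches gives a finite \'etale cover $Y_a\ra\fS_a$. By normalizing, we identify $Y_a$ with a union of components of the stack of prestable curves with $2a$ additional heavy markings and only $+$-nodes. The Euler class of the normal bundle pulls back to $\prod_{e=1}^a(-\psi_e-\psi'_e)$.

\begin{Lemma}\label{injective}
A class in $H^*(\fM^c)$ which vanishes on every $Y_a$ is zero.
\end{Lemma}
\begin{proof}
We first show that the Euler class is not a zero divisor. Insert a component, with a $+$-node, at the first marking of each of the $a$ pairs. The new curves again lie in $Y_a$, so we obtain a morphism $\beta:Y_a\times[\AAA^1/\CC^*]^a\ra Y_a$ which is the identity over the open point. If $\prod_e(\psi_e+\psi'_e)\,\alpha=0$, then
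\[ \prod_e(u_e+\psi_e+\psi'_e)\,\beta^*\alpha=0\quad\text{in } H^*(Y_a)[u_1,\dots,u_a]. \]
The factors are monic, so $\beta^*\alpha=0$. Setting all $u_e=0$ gives $\alpha=0$.

Now $H^*(\fS_a)$ injects into $H^*(Y_a)$. Suppose the given class vanishes on the open locus with fewer than $a$ nodes of color $\flat$. On the locus with at most $a$ such nodes it is then the Gysin image of some $\alpha\in H^*(\fS_a)$. Its restriction to $\fS_a$ is $\alpha$ times the Euler class, so $\alpha=0$. The complements of these open loci have arbitrarily large codimension, and the Lemma follows by induction.
\end{proof}

\begin{Lemma}\label{restriction}
The pull-back of $\Omega(h)$ to $Y_a$ is $\Omega\big(h;\bigotimes_eK(\psi_e,\psi'_e)\big)$.
\end{Lemma}
\begin{proof}
Insert a component, with a $+$-node, at both branches of every $\flat$-node. Each $\flat$-node becomes the node of a conic $C_{\psi_e+u_e,\psi'_e+u'_e}$. Split the $2a$ new nodes by Lemma \ref{splitting} and set $u_e=u'_e=0$.
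\end{proof}

\subsection{The graph sum}
Theorem \ref{Main1} follows from Lemma \ref{restriction} and the next statement, which will be used again in \S\ref{proof of limit}.

\begin{Prop}\label{graph sum}
Let $K'(z,w)=\Delta_X-(z+w)V'(z,w)$, where $V'\in H^*(X\times X)[z,w][[q]]$ is symmetric and vanishes at $q=0$. Suppose $\alpha\in H^*(\fM^c)[[q]]$ pulls back to $\Omega(h;K'^{\ot a})$ on every $Y_a$. Then the restriction of $\alpha$ to $\Mbar_{g,n}$, with all nodes colored $\flat$, is
\[ (e^{V'}\Omega^{0+})_{g,n}(S(z)h_1,\dots,S(z)h_n). \]
\end{Prop}
\begin{proof}
Let $\fD_b$ be the stack of colored curves with $b$ chosen $\flat$-nodes, ordered and with ordered branches. The map $\xi_b:\fD_b\ra\fM^c$ is finite and unramified. Let $\nu_b$ be the morphism which normalizes the chosen nodes, makes their branches heavy markings, and recolors all other nodes $+$. Put
\[ \alpha':=\sum_{b\geq0}\frac{1}{2^b\,b!}\,\xi_{b*}\nu_b^*\,\Omega(h;V'^{\ot b}). \]

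The fiber product of $\fD_b$ and $Y_a$ over $\fM^c$ consists of $2^bb!$ copies of $Y_a$ for each subset $E\subset\{1,\dots,a\}$ of size $b$. The excess class on these copies is $\prod_{e\in E}(-\psi_e-\psi_e')$. The nodes outside $E$ have been recolored $+$, so Lemma \ref{splitting} applies to them. Hence $\alpha'$ pulls back to
\[ \sum_E\Omega\Big(h;\bigotimes_{e\in E}(-\psi_e-\psi'_e)V'\ot\bigotimes_{e\notin E}\Delta_X\Big)=\Omega(h;K'^{\ot a}). \]
By Lemma \ref{injective}, $\alpha=\alpha'$.

Over $\Mbar_{g,n}$ the map $\nu_b$ takes values in stable curves with only $+$-nodes. By Lemma \ref{tube}(3), the class $\Omega$ on these is a product of classes $\Omega^{0+}$, with $S(z)h_a$ at the original markings. The sum over $b$ with weights $1/(2^bb!)$ is the sum over stable graphs with weights $1/|\Aut\,\Gamma|$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}

\subsection{Overview}
In this section $X$ is Calabi-Yau, all nodes have color $\flat$, and all markings are light. We prove a statement which also covers the conic.

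\begin{Prop}\label{rational}
Let $B$ be a connected Deligne-Mumford stack of finite type, smooth over $\fM$, with family $(C,p_1,\dots,p_n)$ of connected curves. Assume that $\Theta:=\omega_{C/B}(c\sum p_a)$ is relatively ample for some $c\geq1$. Then
\[ \Omega(h)\in H^*(B)\ot\QQ[q,\fd(q)^{-1}]. \]
\end{Prop}

We add fields so that the virtual dimension grows with the degree. The generating series of the resulting master space are polynomials. The Quot scheme is one of its fixed loci, and we isolate it by means of an insertion whose coefficients are rational in $q$.

\subsection{The master space}
Put $\cA:=\Theta^{\ot2}$. On every component of every fiber, $\deg\cA$ is positive and exceeds $\deg\omega_C$. Let $M_d\ra B$ parametrize data $(\rho,L,s)$ satisfying $(\flat)$ and $W(s)=0$, together with sections
\[ y_i\in H^0(C',L_i\ot\rho^*\cA^{-1}). \]
We now require only that no \emph{pair} $(s_i,y_i)$ vanish identically on a noncontracted component. Step 1 of Lemma \ref{proper}, applied to $\cO^{\oplus N_i}\oplus\cA^{-1}$, shows that $M_d$ is proper over $B$. Its obstruction theory is given by the sum of \eqref{POT} and $\bigoplus_iR\pi_*(L_i\ot\rho^*\cA^{-1})$.

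\begin{Lemma}
This obstruction theory is perfect.
\end{Lemma}
\begin{proof}
Take $(\beta_j)$ as in Lemma \ref{perfect} and a noncontracted component $Z$. All $L_i$ have nonnegative degree on $Z$. If $s_i|_Z=0$, then $y_i|_Z\neq0$, so
\[ \deg L_i|_Z\geq\deg\rho^*\cA|_Z>\deg\omega_{C'}|_Z. \]
Hence $\beta_j|_Z=0$ whenever $W_j$ involves such a factor $i$. The other equations involve only factors for which $s_i|_Z\neq0$. By generality their differentials are independent at the generic point of $Z$, so the other $\beta_j$ vanish on $Z$ as well. The chains are treated as before.
\end{proof}

Let $\CC^*$ scale all the $y_i$, with equivariant parameter $\lambda$. We linearize $L_i$ so that $s_i$ is invariant and $y_i$ is a section of a bundle of class $c_1(L_i)-c_1(\cA)+\lambda$. At a fixed point, exactly one of $s_i,y_i$ is nonzero on each noncontracted component. The weight of $L_i$ there is $0$ or $-\lambda$, respectively.

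Let $B_m$ be the $m$-fold fiber power over $B$ of the smooth locus of $C\ra B$. We pull $M_d$ back to $B_m$. The curve now has $n+m$ sections through its smooth locus, which are allowed to meet. For such a section $p$, let $\psi_p$ be its cotangent class, put $a_p:=c_1(\cA|_p)$, and let $H_p=(H_{1,p},\dots,H_{k,p})$ be the equivariant first Chern classes of the $L_i|_p$.

\subsection{Adding a base-point}
Fix $i$ and $p$, and let $d'$ be $d$ with $d_i$ lowered by one. Define $\iota:M_{d'}\ra M_d$ by replacing $L_i$ with $L_i(p)$ and multiplying $s_i,y_i$ by the canonical section of $\cO(p)$.

\begin{Lemma}\label{shift}
We have
\[ H_{i,p}^{N_i}(H_{i,p}+\lambda-a_p)\cap[M_d]^{\vir}=\iota_*\Big(\prod_j\prod_{b=1}^{l_{ij}}(l_j\cdot H_p-b\psi_p)\cap[M_{d'}]^{\vir}\Big). \]
\end{Lemma}
\begin{proof}
Denote the data on $M_{d'}$ by primes, and the canonical section by $\tau$. Since $W_j(s)=\tau^{l_{ij}}W_j(s')$ and $\tau$ is not a zero divisor, $\iota$ identifies $M_{d'}$ with the zero locus of $(s_i,y_i)|_p$. The factor on the left is the Euler class of the bundle in which this section takes values.

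By functoriality of virtual classes, the left side is the push-forward of the virtual class of the zero locus for its induced obstruction theory. This theory has the same fields as that of $M_{d'}$, but its equations take values in $L^{l_j}$ instead of $L'^{l_j}$. The natural map from the tangent-obstruction complex of $M_{d'}$ to the induced one has cone $E[-1]$, where
\[ E=\bigoplus_j\pi_*\big(L^{l_j}/L'^{l_j}\big) \]
is a vector bundle. So the induced virtual class is the Euler class of $E$ capped with $[M_{d'}]^{\vir}$. Filtering by the order of the pole at $p$ shows that $E$ has Chern roots $l_j\cdot H_p-b\psi_p$, for $1\leq b\leq l_{ij}$.
\end{proof}

\subsection{Proof of Proposition \ref{rational}}
For a polynomial $h$ in all the $H_{i,p}$, with coefficients in $H^*(B_m)[\lambda,q]$, put
\[ \Phi(h):=\sum_dq^d\,\pr_*(h\cap[M_d]^{\vir})\in H^*(B_m)[\lambda][[q]]. \]
Since $X$ is Calabi-Yau, the relative virtual dimension of $M_d$ is $|d|$ plus a constant. For large $|d|$ the push-forward has negative degree and vanishes. Thus $\Phi(h)$ is a \emph{polynomial} in $q$. We divide the rest of the argument into steps.

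\emph{Step 1: A relation on each group of fixed loci.}
On a connected component of the fixed locus, $H_{i,p}+\sigma_{i,p}\lambda$ is nilpotent for a unique $\sigma_{i,p}\in\{0,1\}$. Virtual localization \cite{GP} gives $\Phi=\sum_\sigma\Phi_\sigma$, where $\Phi_\sigma$ collects the components with given $\sigma=(\sigma_{i,p})$. The functional $\Phi_\sigma$ extends to the completed ring
\[ \cR_\sigma:=H^*(B_m)[\lambda^{\pm1}][[H+\sigma\lambda]][[q]]. \]
The map $\iota$ preserves $\sigma$. Also $\iota^*H=H+\delta$, where the entries of $\delta$ are zero or restrictions of $c_1(\cO(p))$ to sections, and so come from $B_m$. Lemma \ref{shift} therefore gives
\begin{equation}\label{PF}
\Phi_\sigma\big(H_{i,p}^{N_i}(H_{i,p}+\lambda-a_p)\,h(H)\big)=q_i\,\Phi_\sigma\Big(\prod_{j,b}(l_j\cdot H_p-b\psi_p)\,h(H+\delta)\Big)
\end{equation}
for all $h\in\cR_\sigma$. Put
\[ D_i(H):=H_i^{N_i}(H_i+\lambda)-q_i\prod_j(l_j\cdot H)^{l_{ij}}, \]
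and let $\fa\subset\cR_\sigma$ be the ideal generated by all the $D_i(H_p)$. Let $\fn:=H^{>0}(B_m)$ and choose $\nu$ with $\fn^\nu=0$.

If $h\in\fa^{t+\nu}$, then $h(H+\delta)-h(H)\in\fn\fa^t$ by Taylor's formula. So \eqref{PF} shows that $\Phi_\sigma(\fa^{t+\nu+1})\subset\fn\,\Phi_\sigma(\fa^t)$ for all $t$. Iterating,
\begin{equation}\label{annihilate}
\Phi_\sigma(\fa^\mu)=0,\qquad\mu:=\nu(\nu+1).
\end{equation}

\emph{Step 2: A rational projector.}
Let $\Lambda:=\QQ[\lambda^{\pm1},q,\fd(q/\lambda)^{-1}]$, a subring of $\QQ[\lambda^{\pm1}][[q]]$, and let $\fm:=(H_1,\dots,H_k)\subset\Lambda[H]$. The lowest order parts of the $D_i$ are, up to the factor $\lambda$, the forms \eqref{forms} at $q/\lambda$. Their resultant is a unit in $\Lambda$, so they generate an ideal containing some power $\fm^t$. It follows that
\[ \fm^t\subset(D_1,\dots,D_k)+\fm^{t+1}. \]
By Nakayama's lemma there is $e\in1+\fm$ with $e\,\fm^t\subset(D_1,\dots,D_k)$. Choose a multiple $\epsilon\in\Lambda[H]$ of $e^\mu$ with $\epsilon\equiv1$ modulo $\fm^{t\mu}$.

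Fix a section $p$. If some $\sigma_{i,p}=1$, then $H_{i,p}$ is a unit in $\cR_\sigma$. Hence $e(H_p)\in\fa$ and $\epsilon(H_p)\in\fa^\mu$. If all $\sigma_{i,p}=0$, then $e(H_p)$ is a unit. Hence the monomials of degree $t$ in $H_p$ lie in $\fa$, and $\epsilon(H_p)\equiv1$ modulo $\fa^\mu$. By \eqref{annihilate},
\begin{equation}\label{level zero}
\Phi_0(h)=\Phi\Big(h\prod_p\epsilon(H_p)\Big)\in H^*(B_m)\ot\Lambda
\end{equation}
for every polynomial $h$.

\emph{Step 3: Integrating out the auxiliary points.}
Take $h=\prod_ah_a(H_{p_a})$. For a fixed point of $M_d$ over $B$, let $b$ be the degree of $\Theta$ on the union of the components of $C$ on which all the $y_i$ vanish. This is a locally constant function on the fixed locus, with values between $0$ and $b_0:=\deg\Theta$. Let $Z_b\in H^*(B)[\lambda^{\pm1}][[q]]$ be the localization contribution of the components with given $b$ on which all the $L_i|_{p_a}$ have weight zero.

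Let $\Sigma\subset C$ be the locus of nodes. The residue trivializes $\Theta^{\ot2}$ along $\Sigma$, so $c_1(\Theta)$ lifts to a class $\xi\in H^2(C,\Sigma)$. On the smooth locus, $\xi$ has proper support over $B$. Multiplication by $\xi$ on each factor, followed by integration along the fibers, defines a map $H^*(B_m)\ra H^*(B)$ which commutes with base change and proper push-forward.

Apply this map to \eqref{level zero}. The fixed locus over $B_m$ is the pull-back of the one over $B$. The condition $\sigma=0$ confines each auxiliary point to the subcurve where all the $y_i$ vanish, and the integral of $\xi$ over this subcurve is $b$. Therefore
\[ \sum_{b=0}^{b_0}b^mZ_b\in H^*(B)\ot\Lambda\qquad\text{for all } m\geq0. \]
Inverting a Vandermonde matrix, we find that each $Z_b$ lies in $H^*(B)\ot\Lambda$.

\emph{Step 4: Final calculation.}
Since $\Theta$ is ample, $b=b_0$ means that $y$ vanishes on all noncontracted components. By $(\flat)$ it then vanishes on the chains too. So this fixed locus is $Q_d$, with its own virtual class. Its virtual normal bundle is $\bigoplus_iR\pi_*(L_i\ot\rho^*\cA^{-1})$, with weight $\lambda$ and rank $|d|-r_0$, where $r_0:=k(\deg\cA+g-1)$. The inverse Euler class is $\lambda^{r_0-|d|}$ plus terms of positive cohomological degree.

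The virtual dimension of $Q_d$ does not depend on $d$. So for homogeneous $h$, the part of $Z_{b_0}$ of lowest possible degree in $H^*(B)$ is
\[ \lambda^{r_0}\,\Omega(h)(q/\lambda). \]
It lies in $H^*(B)\ot\Lambda$. Setting $\lambda=1$ proves the Proposition. Theorem \ref{Main2} is the case $B=\Mbar_{g,n}$, $c=1$. \qed

\begin{Rmk}\label{growth}
If $k=1$, put $\kappa:=\prod_jl_j^{l_j}$. Then $D_1=H^{N_1}(H+\lambda-\kappa q)$, and we may take $e=1+H/(\lambda-\kappa q)$. The argument then works with $\Lambda=\QQ[\lambda,q,(\lambda-\kappa q)^{-1}]$, so $\lambda^{r_0}\Omega(h)(q/\lambda)$ is regular at $\lambda=0$. In other words, $\Omega(h)=O(q^{r_0})$ at infinity. For $B=\Mbar_g$ we have $r_0=5g-5$.
\end{Rmk}

\section{Identification of the propagator}
Throughout this section $X$ is a threefold as in \S\ref{mirror}.

\subsection{The operator $S$ and the $I$-function}\label{S and I}
The small $I$-function of $X$ is $\sum_dq^dI^{(d)}(z)$, with
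\[ I^{(d)}(z)=\frac{\prod_j\prod_{b=1}^{l_j\cdot d}(l_j\cdot H+bz)}{\prod_i\prod_{b=1}^{d_i}(H_i+bz)^{N_i}}. \]
We compute $S(z)h$ by localization on $\PP^1_z$, as in \cite[\S5]{CK0}. A fixed quasimap has a base-point of some order $d$ at $0$, is constant on the rest of the line, and may have a chain over $\infty$. The base-point contributes $h(H-dz)I^{(d)}(-z)$. The chains contribute an operator $1+O(1/z)$, because of the smoothing factor at the attaching node. Hence
\[ S(z)h=(1+O(1/z))\sum_dq^d\,h(H-dz)\,I^{(d)}(-z). \]
The coefficients of $S(z)$ are polynomial in $z$, so this Birkhoff factorization determines $S(z)$ from the $I$-function.

For example, let $k=1$ and use the basis $1,H,H^2,H^3$. Write $I=I_0+I_1H/z+\cdots$ and $\theta=q\,d/dq$. The generators of \cite{YY}, in the normalization of \cite{CGL2}, are
\[ \mathsf{A}=\theta\log\big(1+\theta(I_1/I_0)\big),\qquad\mathsf{B}_a=\theta^aI_0/I_0. \]
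The factorization shows that $U(z)^{-1}$ has first row $(1,-\mathsf{B}_1z,\mathsf{B}_2z^2,-\mathsf{B}_3z^3)$, and that its entry in row $H$ and column $H^2$ is $-(\mathsf{A}+2\mathsf{B}_1)z$. The other two entries above the diagonal are determined from these by \eqref{propagator} at $w=-z$.

\subsection{Proof of Theorem \ref{BCOV}}
The class $K$ has degree $3$, so $V$ has degree $2$. The only odd cohomology of $X$ is $H^3$, so $V$ involves only even classes and $P$ is defined. Theorem \ref{Main1} says that $\Omega^\flat=e^{-P}(\Omega^{0+}\circ S)$. Applying $e^P$ gives the formula for $F_g$. The vertex contributions are rational by Theorem \ref{Main2}.

It remains to prove \eqref{propagator}. The conic $C_{z,w}$ is the special fiber of the family over $[\AAA^1/(\CC^*)^2]$, an open substack of the stack of two-pointed rational curves. Apply Proposition \ref{rational}, with $c=2$, to finite dimensional approximations of this stack. We conclude that the matrix $G(z,w)$ has entries in $\QQ(q)[z,w]$.

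Let $\eta$ be the Poincar\'e pairing on $H^{ev}(X)$, and regard the even part of $K$ as a matrix. The cotangent classes at the two points $\infty$ are $-z$ and $-w$. By Lemma \ref{tube},
\[ G(z,w)=S(-z)^T\eta\,K(z,w)\,\eta\,S(-w),\qquad G(z,-z)=S(-z)^T\eta\,S(z). \]
By homogeneity $\det G(z,-z)$ does not depend on $z$, and it is nonzero. Hence
\[ K^{\rat}(z,w):=S(z)^{-1}K(z,w)S(w)^{-T}=G(z,-z)^{-1}G(z,w)\,G(w,-w)^{-T} \]
has entries in $\QQ(q)[z,w]$. With $G_0:=G(0,0)$ we also have $\eta^{-1}=S(0)G_0^{-1}S(0)^T$, so
\[ S(z)^{-1}\eta^{-1}S(w)^{-T}=U(z)G_0^{-1}U(w)^T. \]
Subtracting the last two formulas gives \eqref{propagator}. \qed

\subsection{Proof of Theorem \ref{limit}}\label{proof of limit}
Over $\fM^c$, extract $m$-th roots at the $\flat$-nodes only, subdivide these nodes, and color the new nodes $\flat$. The root stack has the same rational cohomology as $\fM^c$. So the value of $\Omega$ on the subdivided family is a class $\Omega^{(m)}$ on $\fM^c$, whose degree on $\Mbar_g$, with all nodes colored $\flat$, is $f_g^{(m)}$.

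Let $\sK(z,z')=1-(z-z')\sV(z,z')$ be the operator on $H^*(X)$ defined by $K(z,-z')$. It is the identity on $H^3(X)$. Consider a node with cotangent classes $z$ and $-z'$. The $m$ nodes which replace it have the same smoothing parameter, so their cotangent classes are $(z_{b-1},-z_b)$, with
\[ z_b=z+b(z'-z)/m. \]
By Lemma \ref{restriction} and Lemma \ref{tube}(1), $\Omega^{(m)}$ satisfies the hypothesis of Proposition \ref{graph sum}, with $K'$ given by the operator
\[ \sK_m(z,z')=\sK(z_0,z_1)\,\sK(z_1,z_2)\cdots\sK(z_{m-1},z_m). \]

Each coefficient in $q$ of this product is a finite combination of Riemann sums for iterated integrals of polynomials. As $m\ra\infty$ the product converges to $R(z)R(z')^{-1}$, where
\[ \frac{dR}{dz}=-\sV(z,z)R(z),\qquad R(0)=1. \]
The two-tensors defined by the $\sK_m$ are symmetric, hence so is their limit. This says that $R(-z)^{-1}$ is the adjoint of $R(z)$. Thus $R$ is symplectic and the limiting tensor is $(R(z)\ot R(w))\Delta_X$. Proposition \ref{graph sum} now gives the existence of $f_g^\infty$ and the stated formula.

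For rationality, work on $H^{ev}(X)$. The matrix
\[ S(z)^{-1}\sK(z,z')S(z')=K^{\rat}(z,-z')\,G(z',-z') \]
has entries in $\QQ(q)[z,z']$. It is homogeneous of degree zero and equals $1$ for $z=z'$. So it is $1$ plus $(z-z')$ times a matrix which strictly lowers the cohomological degree. In a product of $m$ such matrices, only terms with at most three nontrivial factors survive. Hence $S(z)^{-1}\sK_m(z,z')S(z')$ is a polynomial in $1/m$ over $\QQ(q)[z,z']$. Its limit at $z'=0$ is the unipotent matrix $U_0(z):=S(z)^{-1}R(z)S(0)$, which is therefore rational.

Finally, by Theorem \ref{Main1} we have $f_g^\infty=\int(e^{P'}\Omega^\flat)_{g,0}$, where
\[ P':=(S(z)^{-1}\ot S(w)^{-1})(V_\infty-V)=\frac{K^{\rat}(z,w)-U_0(z)G_0^{-1}U_0(w)^T}{z+w}. \]
All edges and vertices in this finite sum are rational, so $f_g^\infty$ is rational. \qed

\subsection{The quintic in genus one}\label{elliptic}
We prove \eqref{f1}. The degree zero term is $-\frac1{24}\int_XHc_2(T_X)=-\frac{25}{12}$.

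Let $d\geq1$. The compactified Jacobian $J$ over $\Mbar_{1,1}$ is the universal curve. Its point $x$ corresponds to $L=\cO((d-1)p+x)$, with a bridge inserted when $x$ is the node. Normalize $L$ to be trivial along $p$. Since $H^1(L^a)=0$ for $a\geq1$, the sheaves $E_a:=\pi_*L^a$ are vector bundles, and the virtual class is the Euler class of $E_5(5)$ on the bundle of lines in $E_1^{\oplus5}$. The coefficient of $q^d$ in \eqref{f1} is therefore
\[ 5^{5d}\int_J\frac{\sum_b5^{-b}c_b(E_5)}{c(E_1)^5}. \]

Let $\ell=c_1(L)$, let $\omega=c_1(\omega_\pi)$, and let $\Sigma$ be the locus of nodes. By Grothendieck-Riemann-Roch, the degree one part of the logarithm of the integrand is a multiple of the Hodge class, whose square is zero. The degree two part is
\[ 5\,\mathrm{ch}_2(E_1)-\tfrac1{25}\,\mathrm{ch}_2(E_5)=\pi_*\big(-\ell^2\omega+\tfrac25\,\ell\cdot[\Sigma]\big). \]
The normalized Poincar\'e bundle of an elliptic curve has self-intersection $-2$, and $\omega$ is the pull-back of the Hodge class, so $\int\ell^2\omega=-2/24$. Before normalization $L$ is trivial on $\Sigma$. Normalizing subtracts the divisor $x=p$, which meets $\Sigma$ in one point with two automorphisms, so $\int_\Sigma\ell=-1/2$. The integral is $\frac1{12}-\frac15=-\frac7{60}$ for every $d\geq1$, as claimed.

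\end{document}
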